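\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\PH}{\operatorname{PH}}
\newcommand{\Gibbs}{\operatorname{Gibbs}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\vep}{\varepsilon}

\title{Minimal strong foliations in the $C^r$ topology}
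\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A strong foliation of a partially hyperbolic diffeomorphism is dynamically minimal if it saturates no proper compact invariant set. We prove that, for every $2\le r\le\infty$ and center of any dimension, both strong foliations are dynamically minimal for a $C^r$ generic accessible diffeomorphism preserving volume or a symplectic form. The proof turns the upper semi-continuity of entropy along expanding foliations into an escape estimate at polynomially small scales, where a random smooth perturbation acts on all leaves at once.

For one-dimensional center we deduce that every leaf of both strong foliations is dense, for a $C^1$ open and $C^r$ dense set of volume preserving partially hyperbolic diffeomorphisms. This answers a question of Crovisier and Potrie as regards minimality in the conservative class.

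The same perturbation shows that the strong unstable foliation of a $C^r$ generic transitive Anosov diffeomorphism is minimal, whatever the dimensions of the bundles.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}

A foliation of a closed connected manifold $M$ is \emph{minimal} if each of its leaves is dense.

The foliations studied here come from \emph{partially hyperbolic} diffeomorphisms. Such a map $f$ preserves a continuous splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s$ and $E^u$ non-trivial, such that for a suitable metric and unit vectors in the three bundles at any point,
$$\|Df v^s\|<\min\{1,\|Df v^c\|\}\le\max\{1,\|Df v^c\|\}<\|Df v^u\|.$$
The bundles $E^s$ and $E^u$ are tangent to the strong foliations $\cF^s$ and $\cF^u$. A \emph{$u$-lamination} is a non-empty compact union of leaves of $\cF^u$, so $\cF^u$ is minimal when $M$ is the only one. We call $\cF^u$ \emph{$f$-minimal}, or dynamically minimal, when $M$ is the only $f$-invariant one. The same terms are used for $\cF^s$. Both properties fail for the product of an Anosov map with the identity.

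A set is \emph{bi-saturated} if it is a union of leaves of $\cF^s$ and also a union of leaves of $\cF^u$. The map is \emph{accessible} if $M$ is the only non-empty bi-saturated set. Let $\PH^r_m(M)$ and $\PH^r_\omega(M)$ be the spaces of $C^r$ partially hyperbolic diffeomorphisms preserving a smooth volume $m$ and a symplectic form $\omega$, respectively. Throughout the paper $2\le r\le\infty$. Our first result says that, generically, one foliation alone does what accessibility asks of the pair:

\begin{main}\label{main.A}
Each of $\PH^r_m(M)$ and $\PH^r_\omega(M)$ has a $C^r$ residual subset $\cR$ with the following property. If $f\in\cR$ is accessible, then $\cF^s$ and $\cF^u$ are $f^q$-minimal for every $q\ge1$. If, in addition, $f$ has a periodic orbit along which $E^c$ is contracted (resp.\ expanded), then $\cF^u$ (resp.\ $\cF^s$) is minimal.
\end{main}

No condition is imposed on the dimension, integrability or bunching of the center. By Dolgopyat and Wilkinson \cite{DW}, accessibility holds on a $C^1$ open and dense subset of both spaces.

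The search for robust minimality began with Bonatti, D\'iaz and Ures \cite{BDU}. For $C^1$ open and dense robustly transitive maps with one-dimensional center, they obtained minimality of one of the two foliations (see also \cite{RRU07}). Criteria for robustness were given by Pujals and Sambarino \cite{PS} and by Avila, Crovisier and Wilkinson \cite{ACW}, and examples with two robustly minimal foliations appear in \cite{RUY}. For center of higher dimension, \cite{ACN} gives density of almost every leaf for $C^1$ generic conservative maps.

The obstacle in the $C^r$ topology is that a small perturbation supported on a ball of radius $\delta$ moves points by only about $\delta^r$. Moreover, one perturbation has to serve all leaves. Here is how partial entropy deals with this. Yang \cite{Y} proved that the entropy along an expanding foliation is upper semi-continuous, and combined this with the entropy formula to control Gibbs $u$-states under $C^1$ perturbations. He also observed that, for accessible maps, a measure satisfying the entropy formula along both strong foliations has full support \cite[Section 6.4]{Y}. From these two facts we deduce that the points avoiding an open set for $n$ iterates have exponentially small volume, uniformly near $f$. Hence most points of \emph{every} ball of radius $\delta^{r+1}$ reach the open set in time $O(\log\frac1\delta)$. We then displace each $\delta$-ball by an independent random vector of size $\delta^{r+1}$. Every leaf gets $(\log\frac1\delta)^2$ independent chances of success, while only polynomially many leaves have to be tested.

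The escape estimate is a quantitative form of Brin's transitivity theorem \cite{Br}. Random perturbations were used to handle whole families of unstable disks in the construction of blenders by Moreira and Silva \cite{MS} and by Avila, Crovisier and Wilkinson \cite{ACW21}. Our perturbation needs no horseshoe and no linearization.

\subsection{One-dimensional center}
Crovisier and Potrie \cite{CP} recently proved that a $C^1$ open and dense set of partially hyperbolic diffeomorphisms with one-dimensional center have a trapping region, are Anosov, or have both strong foliations robustly minimal. They obtain the volume preserving version as well, and ask whether their results hold in the $C^r$ topology \cite[Question 1]{CP}. For minimality in the volume preserving class the answer is yes:

\begin{main}\label{main.B}
Among the diffeomorphisms in $\PH^r_m(M)$ with $\dim E^c=1$, there is a $C^1$ open and $C^r$ dense set $\cO$ on which both $\cF^s$ and $\cF^u$ are minimal.

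If $f\in\cO$ has non-zero center exponent for $m$, then both foliations are minimal for every $C^2$ diffeomorphism that is $C^1$ close to $f$, volume preserving or not.
\end{main}

The first assertion makes no assumption on the center exponent or on the manifold.

\subsection{Anosov diffeomorphisms}
Let $\mathcal A^r(M)$ be the space of $C^r$ transitive Anosov diffeomorphisms with a partially hyperbolic splitting in which $E^c\oplus E^u$ is the unstable bundle. The dimension of $E^u$ is fixed, and no volume is preserved. Minimality of $\cF^u$ is delicate here even on $\mathbb T^3$; see \cite[Problem 1.10]{BDU} and \cite[Conjecture 1.2]{GMK}.

\begin{main}\label{main.C}
For $f$ in a $C^r$ residual subset of $\mathcal A^r(M)$, the strong unstable foliation is minimal.
\end{main}

\begin{maincor}\label{main.D}
If $\dim E^c=1$, then $\cF^u$ is minimal on a $C^1$ open and $C^r$ dense subset of $\mathcal A^r(M)$.
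\end{maincor}

Corollary~\ref{main.D} is the stated goal of \cite{ACW}. That paper proves the openness, and announces a proof of density by a probabilistic argument in blenders. Theorem~\ref{main.C} provides density for center of any dimension.

Let us say what is not proved. For $\dim E^c\ge2$, Theorem~\ref{main.A} assumes accessibility and in general gives only $f^q$-minimality. We do not obtain the dissipative dichotomy of \cite{CP} in the $C^r$ topology. Theorem~\ref{main.B} and Corollary~\ref{main.D} rely on the preprint \cite{ACW}; Theorems~\ref{main.A} and \ref{main.C} do not.

\smallskip
\noindent{\bf Outline of the work.}
Section~\ref{s.prelim} collects the tools. The escape estimate is proved in Section~\ref{s.escape}, and the perturbation is built in Section~\ref{s.perturb}. Section~\ref{s.conservative} contains the proofs of Theorems~\ref{main.A} and \ref{main.B}, and Section~\ref{s.anosov} those of Theorem~\ref{main.C} and Corollary~\ref{main.D}. A graph transform estimate is left to the appendix.

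\section{Preliminary}\label{s.prelim}

In this section $f$ is a $C^2$ partially hyperbolic diffeomorphism, $d=\dim M$ and $u=\dim E^u$. The letter $C$ denotes constants that may change from line to line.

\subsection{Unstable disks}
We use an adapted metric in which $E^u$ and $E^{cs}=E^s\oplus E^c$ are almost orthogonal. Fix a thin cone field $\cC$ around $E^u$. A \emph{$u$-disk} is a $C^1$ immersed disk of dimension $u$ tangent to $\cC$. We write $\Delta(y,t)$ for the ball of radius $t$ in the intrinsic metric of a $u$-disk $\Delta$, and $W^u_g(x,t)$ for the ball in a leaf of $\cF^u_g$.

There are a $C^1$ neighborhood $\cU_0$ of $f$ and constants $1<\lambda<L$ and $t_0>0$ with the following standard properties (see \cite{HPS}, \cite[Section 2]{ABV} and \cite[Chapter 11]{BDV}).
\begin{itemize}
\item[(U1)] Each $g\in\cU_0$ preserves $\cC$ and expands its vectors by at least $\lambda$. Both $g$ and $g^{-1}$ are $L$-Lipschitz. The bundle $E^u_g$ lies in the cone of half the width, and the plaques $W^u_g(x,t)$ depend continuously on $(g,x)$.
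\item[(U2)] A ball $\Delta(y,t)$ with $t\le t_0$ that does not reach $\partial\Delta$ is, in the exponential chart at $y$, the graph of a $\frac1{10}$-Lipschitz map over a domain of $E^u_y$. Its volume is comparable to $t^u$. On it, intrinsic and ambient distances differ by a factor less than $\sqrt\lambda$.
\item[(U3)] Let $g$ range in a small $C^2$ neighborhood of $f$. Then the leaves of $\cF^u_g$ have uniformly bounded curvature. If $\Delta$ is a $u$-disk of bounded curvature, the Jacobians of $g^j|_\Delta$ at two points have uniformly bounded ratio whenever their images are $t_0$-close in $g^j(\Delta)$.
\end{itemize}

\begin{lemma}\label{l.cover}
In the setting of {\rm(U3)}, let $\Delta=\Delta(y,t)$ be a complete ball with $t\le t_0$, and put $\Delta'=\Delta(y,t/2)$ and $\sigma=\frac14\min\{\lambda^jt,t_0\}$. Let $X\subset M$ be a Borel set, and consider the balls of radius $\sigma$ in $g^j(\Delta)$ centered in $g^j(\Delta')$.
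\begin{itemize}
\item[(a)] If $X$ occupies a proportion at most $p$ of each of them, then
$$\Leb_\Delta(\Delta'\cap g^{-j}X)\le Cp\Leb_\Delta(\Delta).$$
\item[(b)] If $X$ occupies a proportion at least $p$ of each of them, then
$$\Leb_\Delta(\Delta\cap g^{-j}X)\ge C^{-1}p\Leb_\Delta(\Delta).$$
\end{itemize}
\end{lemma}

\begin{proof}
Take a maximal $\sigma$-separated subset of $g^j(\Delta')$. The $\sigma$-balls around its points cover $g^j(\Delta')$, stay away from the boundary of $g^j(\Delta)$, and have bounded overlap by (U2). By (U3), pulling back one of these balls changes proportions by a bounded factor. Sum over the balls.
\end{proof}

The next lemma says that a plaque depends only weakly on its remote past. It is proved in Appendix~\ref{s.appendix}.

\begin{lemma}\label{l.past}
There are $C,\gamma>0$ such that the following holds for $g,g'\in\cU_0$, $N\ge1$ and $0<t\le t_0/C$. Let $D=W^u_g(x',3t)$, and suppose that $g'=g$ on $g^{-j}(D)$ for $1\le j\le N$. If $CL^{2N}d(x,x')\le t$, then every point of $W^u_{g'}(x,t)$ is within
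$$C\big(e^{-\gamma N}+L^{2N}d(x,x')\big)$$
of $D$.
\end{lemma}

\subsection{Partial entropy and Gibbs $u$-states}
For an invariant probability $\mu$, let $h^u_\mu$ be its entropy along $\cF^u$, as defined in \cite{LY,Y}. Put $J^u=|\det Df|_{E^u}|$. A \emph{Gibbs $u$-state} is an invariant probability whose conditional measures along $\cF^u$ are absolutely continuous. These measures form a non-empty compact convex set $\Gibbs^u(f)$.

\begin{proposition}\label{p.gibbs}\mbox{}
\begin{itemize}
\item[(1)] The function $\mu\mapsto h^u_\mu$ is upper semi-continuous.
\item[(2)] $h^u_\mu\le\int\log J^u\,d\mu$, with equality if and only if $\mu\in\Gibbs^u(f)$.
\item[(3)] If the center exponents of $\mu$ are non-positive, then $h^u_\mu=h_\mu(f)$.
\item[(4)] The support of a Gibbs $u$-state is a $u$-lamination, and its ergodic components are Gibbs $u$-states. An ergodic Gibbs $u$-state with negative center exponents has a basin of positive volume.
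\item[(5)] For Lebesgue almost every point of any leaf of $\cF^u$, all limits of its empirical measures are Gibbs $u$-states.
\end{itemize}
\end{proposition}

Item (1) is the first main theorem of \cite{Y}; see also \cite{HHW}. Items (2) and (3) are from \cite{L,LY}, as recalled in \cite[Section 5.1]{Y}. For (4) and (5) see \cite[Section 11.2]{BDV}.

Write $S_n\psi$ for Birkhoff sums. A subset of a leaf is \emph{$(n,\vep)$-separated} if any two of its points are at leafwise distance at least $\vep$ at some time in $\{0,\dots,n-1\}$. We need one half of the variational principle for unstable pressure.

\begin{proposition}[{\cite[Theorem A]{HWZ}}]\label{p.pressure}
Let $\psi$ be continuous, with
$$\sup_\mu\Big(h^u_\mu+\int\psi\,d\mu\Big)<-a.$$
Then there is $\delta_0>0$ such that, for every $x\in M$, every $\vep>0$ and every $n$ large depending on $x$ and $\vep$, each $(n,\vep)$-separated subset $E$ of $\overline{W^u_f(x,\delta_0)}$ satisfies $\sum_{y\in E}e^{S_n\psi(y)}\le e^{-an}$.
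\end{proposition}

\subsection{Transverse laminations}
This subsection is used only for Theorem~\ref{main.B} and Corollary~\ref{main.D}. Assume that $\dim E^c=1$, and put $\varphi^c=\log\|Df|_{E^c}\|$.

An invariant $u$-lamination $\Lambda$ has \emph{property SH} \cite{PS,ACW} if there are $R,C,b>0$ such that each $W^u_f(x,R)$, $x\in\Lambda$, contains a point $y$ with $S_n\varphi^c(f^k y)\ge bn-C$ for all $k,n\ge0$. Avila, Crovisier and Wilkinson introduced a crossing property for $u$-laminations called \emph{$s$-transversality} \cite[Definition 1.1]{ACW}. We use it only through the following statements.

\begin{proposition}\label{p.ACW}\mbox{}
\begin{itemize}
\item[(1)] If $\cF^u$ is $f$-minimal and $E^s\oplus E^u$ is not integrable, then $M$ is $s$-transverse.
\item[(2)] If $M$ is $s$-transverse for $f$, then so is every invariant $u$-lamination of every diffeomorphism $C^1$ close to $f$.
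\item[(3)] If $M$ is $s$-transverse and $\cF^u$ is $f$-minimal, then $\cF^u$ is minimal.
\item[(4)] If $f$ is transitive, an invariant $s$-transverse $u$-lamination with property SH equals $M$.
\item[(5)] If $M$ has property SH, both strong foliations are minimal and $E^s\oplus E^u$ is not integrable, then both strong foliations are minimal for every $C^2$ diffeomorphism $C^1$ close to $f$.
\end{itemize}
\end{proposition}

Items (1), (2) and (3) are Propositions 1.4, 1.3 and 1.5 of \cite{ACW}. Item (4), and item (5) for $\cF^u$, are corollaries of Theorem C there, stated in its Section 1.5. Item (5) for $\cF^s$ is the main theorem of \cite{PS}.

\section{Exponential escape}\label{s.escape}

The purpose of this section is to prove:

\begin{theorem}\label{t.escape}
Let $f\in\PH^2_m(M)$, and let $V$ be an open set that meets every non-empty compact bi-saturated set. Then there are $C,c>0$ such that every volume preserving $g$ in a $C^1$ neighborhood of $f$ satisfies
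$$m\{x:\ g^j(x)\notin V\text{ for }0\le j<n\}\le Ce^{-cn}\quad\text{for all }n\ge1.$$
\end{theorem}

\subsection{Uniform large deviations}
For a single diffeomorphism, estimates like the next one are due to Dolgopyat \cite{D} and to Crovisier, Yang and Zhang \cite{CYZ}. We need constants that are uniform on a neighborhood. We write $S^g_n$ for Birkhoff sums under $g$.

\begin{proposition}\label{p.LD}
Let $f$ be $C^2$ and partially hyperbolic, and let $\varphi$ be continuous with $\int\varphi\,d\mu>0$ for every $\mu\in\Gibbs^u(f)$. Then there are $C,c>0$ such that $m\{S^g_n\varphi\le0\}\le Ce^{-cn}$ for all $n$ and all $g$ in a $C^1$ neighborhood of $f$.
\end{proposition}

We first use semi-continuity to produce a potential with negative pressure. Choose $a>0$ with $\int\varphi\,d\mu>a$ on $\Gibbs^u(f)$. By Proposition~\ref{p.gibbs} (1) and (2), the function
$$F(\mu)=h^u_\mu-\int\log J^u\,d\mu$$
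is upper semi-continuous, non-positive, and zero only on $\Gibbs^u(f)$. So $F\le-b<0$ on the compact set of invariant measures with $\int\varphi\,d\mu\le a$. For small $t>0$ we get
$$F(\mu)-t\int\varphi\,d\mu\le\max\{-b/2,-ta\}<0$$
for every invariant $\mu$. Fix such a $t$, put $\psi=-\log J^u-t\varphi$, and choose $c>0$ with
\begin{equation}\label{eq.negative}
\sup_\mu\Big(h^u_\mu+\int\psi\,d\mu\Big)<-7c.
\end{equation}

Let $\delta_0$ be given by Proposition~\ref{p.pressure}. Fix $\vep<\min\{\delta_0,t_0\}/4$ such that $\psi$ varies by less than $c$ on sets of diameter $\vep$. For a $u$-disk $W$, let $W^\circ$ be the set of points at intrinsic distance more than $2\vep$ from $\partial W$. Note that $g(W^\circ)\subset g(W)^\circ$. Call $X\subset W$ \emph{$n$-small} if $g^j(X)$ has diameter at most $\vep$ in $g^j(W)$ for $0\le j\le n$. Put
$$Q_n(X)=\inf\sum_i\sup_{X_i}e^{S_n^g\psi},$$
where the infimum is over finite covers of $X$ by $n$-small subsets $X_i\subset X$.

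\begin{lemma}\label{l.Q}
There are an arbitrarily thin cone field $\cC'$ around $E^u$, a $C^1$ neighborhood $\cU$ of $f$ whose elements preserve $\cC'$, and $C>0$, such that $Q_n(X)\le Ce^{-4cn}$ for every $n$, every $g\in\cU$, every disk $W$ tangent to $\cC'$ and every $0$-small $X\subset W^\circ$.
\end{lemma}

\begin{proof}
We claim that $\cC'$, $\cU$ and an integer $N_1$ can be chosen so that each triple $(g,W,X)$ admits $1\le N\le N_1$ with
\begin{equation}\label{eq.onestep}
Q_N(X)\le e^{-4cN}.
\end{equation}
Otherwise there are triples $(g_k,W_k,X_k)$, with $g_k\to f$ and cones shrinking to $E^u$, for which \eqref{eq.onestep} fails for all $N\le k$. Pick $y_k\in X_k$ and assume $y_k\to x$. Since $E^u$ is uniquely integrable, the balls $W_k(y_k,2\vep)$ converge to $W^u_f(x,2\vep)$ in the $C^1$ topology.

Take $N$ large and a maximal $(N+1,\vep/3)$-separated subset $E$ of $\overline{W^u_f(x,2\vep)}$. By \eqref{eq.negative} and Proposition~\ref{p.pressure}, $\sum_{E}e^{S_N\psi}\le e^{-6cN}$. The leafwise Bowen balls of radius $\vep/3$ around the points of $E$ cover the plaque. Their iterates up to time $N$ have diameter at most $2\vep/3$, and the suprema of $e^{S_N\psi}$ over them add up to at most $e^{-5cN}$. For $k$ large, this finite cover can be transported to $W_k(y_k,\vep)\supset X_k$, and it gives \eqref{eq.onestep}. This contradiction proves the claim.

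For $n\le N_1$, the numbers $Q_n(X)$ are uniformly bounded. For $n>N_1$, take $N$ as in \eqref{eq.onestep}. If $(X_i)$ is a cover of $X$ by $N$-small sets, then each $g^N(X_i)$ is a $0$-small subset of $g^N(W)^\circ$, and
$$Q_n(X)\le\sum_i\Big(\sup_{X_i}e^{S^g_N\psi}\Big)\,Q_{n-N}(g^NX_i).$$
The lemma follows by induction on $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.LD}]
Take $\cC'$ and $\cU$ so small that the Jacobian of $g\in\cU$ on any $u$-plane in $\cC'$ is at least $e^{-c}J^u$. Let $Y=\{S^g_n\varphi\le0\}$. On $Y$ we have $e^{-S^g_n\log J^u}\le e^{S^g_n\psi}$. If $X_i\subset W^\circ$ is $n$-small, then $g^n(X_i)$ has bounded volume, and hence
$$\Leb_W(X_i\cap Y)\le Ce^{cn}\sup_{X_i}e^{S^g_n\psi}.$$
By Lemma~\ref{l.Q}, $\Leb_W(X\cap Y)\le Ce^{-3cn}$ for every $0$-small $X\subset W^\circ$.

Cover $M$ by finitely many boxes smoothly foliated by small disks $D$, each of which extends to a concentric disk $W$ twice as large and tangent to $\cC'$. There is $n_1$, uniform in $g$, such that $g^{n_1}(D)$ lies in $g^{n_1}(W)^\circ$ and is a union of boundedly many $0$-small sets. So $\Leb_D(g^{-n_1}Y)\le Ce^{-3cn}$. By Fubini's theorem, $m(Y)\le Cm(g^{-n_1}Y)\le Ce^{-3cn}$.
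\end{proof}

\subsection{Proof of Theorem~\ref{t.escape}}
Consider the compact convex sets
$$A=\{\mu\in\Gibbs^u(f):\mu(V)=0\}\quad\text{and}\quad B=\Gibbs^u(f^{-1}).$$
They are disjoint, because a measure in both would have a bi-saturated support that misses $V$. By the Hahn--Banach theorem there is a continuous $\varphi$ whose integral is positive on $A$ and negative on $B$. (If $A$ is empty, take $\varphi=-1$.) Let $\chi\ge0$ be continuous and positive exactly on $V$. By compactness, for $K$ large the integral of $\varphi+K\chi$ is positive on all of $\Gibbs^u(f)$.

Suppose $g^j(x)\notin V$ for $0\le j<n$. Then $S^g_n(\varphi+K\chi)(x)=S_n^g\varphi(x)$. According to the sign of this number,
$$S^g_n(\varphi+K\chi)(x)\le0\quad\text{or}\quad S^{g^{-1}}_n(-\varphi)(g^{n-1}x)\le0.$$
Apply Proposition~\ref{p.LD} to $(f,\varphi+K\chi)$ and to $(f^{-1},-\varphi)$. Since $g^{n-1}$ preserves $m$, both sets of points $x$ have exponentially small volume. \qed

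\section{Construction of the perturbation}\label{s.perturb}

In this section $\cD$ is one of $\Diff^r(M)$, $\Diff^r_m(M)$ and $\Diff^r_\omega(M)$, and $f\in\cD$ is partially hyperbolic. In the symplectic case $m$ is the Liouville volume.

\begin{definition}\label{d.spread}
Let $V_0$ be open. For small $\rho$, let $J(\rho)$ be a set of integers in $[1,A\log\frac1\rho]$, where $A$ is a constant. We say that $f$ \emph{spreads small balls to $V_0$ at times $J(\rho)$} if there are $\kappa,\rho_0>0$ and a $C^2$ neighborhood $\cV$ of $f$ in $\cD$ such that
$$m\Big(B\cap\bigcup_{j\in J(\rho)}g^{-j}(V_0)\Big)\ge\kappa\,m(B)$$
for every $g\in\cV$ and every ball $B$ of radius $\rho<\rho_0$.
\end{definition}

\begin{theorem}\label{t.perturb}
Suppose $f$ spreads small balls to $V_0$ at times $J(\rho)$, and let $V$ be an open set containing $\overline{V_0}$. Then every $C^r$ neighborhood of $f$ in $\cD$ contains a map $g$ such that, for some $\rho$, every leaf of $\cF^u_g$ meets $\bigcup_{j\in J(\rho)}g^{-j}(V)$.
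\end{theorem}

The proof takes the rest of the section. It suffices to obtain $g$ close to $f$ in the $C^s$ topology, where $s=r$ if $r$ is finite and $s\ge2$ is arbitrary otherwise. We let $\delta\to0$; no constant below depends on $\delta$.

\subsection{A random diffeomorphism}
Put $\eta=\delta^{s+1}$, and let $\cP$ be a maximal $\delta$-separated subset of $M$. For $p\in\cP$ and $v\in\mathbb R^d$ with $|v|\le\eta$, there is a smooth diffeomorphism $h_{p,v}\in\cD$, depending continuously on $v$, such that:
\begin{itemize}
\item $h_{p,0}$ is the identity, and $h_{p,v}$ is the identity outside $B(p,C_0\delta)$, where $C_0\ge1$ is a constant;
\item on $B(p,3\delta)$, the map $h_{p,v}$ is the translation by $v$ in a chart of a fixed finite atlas;
\item its $C^k$ distance to the identity is at most $C\eta\delta^{-k}$ for $0\le k\le s$.
\end{itemize}
To see this, use charts in which $m$ is Lebesgue measure, or Darboux charts. Let $\beta$ be a bump function equal to $1$ on a large ball. Let $X_v$ be the divergence of the antisymmetric tensor $\beta(x)(v\otimes x-x\otimes v)/(d-1)$ or, in the symplectic case, the Hamiltonian field of $\beta(x)\omega(v,x)$. This field is divergence free, linear in $v$, and equal to $v$ on the ball. Take the time-one map of $x\mapsto X_v((x-p)/\delta)$.

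Split $\cP$ into a bounded number of classes, within each of which the balls $B(p,C_0\delta)$ are disjoint. For $\mathbf v=(v_p)_{p\in\cP}$, let $h_{\mathbf v}$ be the composition of all the $h_{p,v_p}$, in a fixed order that goes class by class. Put
$$g_{\mathbf v}=f\circ h_{\mathbf v}\in\cD.$$
The map $h_{\mathbf v}$ and all its partial compositions are $C\delta$-close to the identity in the $C^s$ topology, and move points by at most $C\eta$. So $g_{\mathbf v}\to f$ in the $C^s$ topology, uniformly in $\mathbf v$. We choose the $v_p$ independently and uniformly in the ball $\{|v|\le\eta\}$.

Next we fix the scales. Let $\rho=\eta/C_1$, with $C_1$ a constant specified in Lemma~\ref{l.trials}. Put
$$\tau=\lceil\log\tfrac1\delta\rceil,\qquad J=J(\rho),\qquad n=\max J\le C\tau,\qquad \ell=50C_0\tau^4\delta.$$
Let $N=C_2\tau$, with the integer constant $C_2$ so large that
\begin{equation}\label{eq.N}
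L^n\big(e^{-\gamma N}+L^{-N}\big)\le\delta^2,
\end{equation}
where $\gamma$ is given by Lemma~\ref{l.past}. Finally, let $j_0$ be the least integer with
\begin{equation}\label{eq.j0}
\lambda^{j_0}\delta\ge\tau\ell.
\end{equation}
Then $j_0=O(\log\tau)$, so $L^{j_0}$ is bounded by a power of $\tau$.

\subsection{Points without short returns}

\begin{lemma}\label{l.noreturn}
For every $\mathbf v$, each leaf of the unstable foliation of $g=g_{\mathbf v}$ contains a point $x'$ with $d(f^jx',x')\ge2\sqrt\delta$ for $1\le j\le j_0$.
\end{lemma}

\begin{proof}
Let $d^u$ be the leafwise distance, and take a minimizing segment $I$ of length $t_0L^{-j_0}/2$ in the leaf. Fix $1\le j\le j_0$, and suppose that $y,y'\in I$ are both moved by at most $3\sqrt\delta$ under $g^j$. By (U1) and (U2),
$$\sqrt\lambda\,d^u(y,y')\le d(g^jy,g^jy')\le d^u(y,y')+6\sqrt\delta.$$
So such points form a subset of $I$ of diameter at most $C\sqrt\delta$. These $j_0$ subsets cannot cover $I$, because $j_0L^{j_0}\sqrt\delta\to0$. Take $x'$ outside them, and use $d(f^jx',g^jx')\le CL^{j_0}\eta<\sqrt\delta$.
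\end{proof}

Take an $L^{-3N}$-dense subset of $M$ with at most $e^{C\tau}$ points. Let $\cN$ consist of those of its points $x$ that satisfy $d(f^jx,x)\ge\sqrt\delta$ for $1\le j\le j_0$. This set does not depend on $\mathbf v$. Each point $x'$ given by Lemma~\ref{l.noreturn} is within $L^{-3N}$ of $\cN$. For $x\in\cN$ put $B_x=B(x,10\ell)$. Since $L^{j_0}\ell/\sqrt\delta\to0$,
\begin{equation}\label{eq.disjoint}
g_{\mathbf v}^j(B_x)\cap B_x=\emptyset\quad\text{for all $\mathbf v$ and }1\le j\le j_0.
\end{equation}

\subsection{Independent trials}
Fix $x\in\cN$. Choose $\tau^4$ points $z_i$ in the ball of radius $\ell/2$ of $E^u_x$, at mutual distances at least $20C_0\delta$. Consider the transversals
$$P_i=\exp_x\{z_i+w:\ w\in E^{cs}_x,\ |w|\le\ell\}.$$
The $i$-th \emph{block} is $\cP_i=\{p\in\cP: d(p,P_i)\le3C_0\delta\}$. The $i$-th \emph{zone} $Z_i$ is the $5C_0\delta$-neighborhood of $P_i$. The zones lie in $B_x$ and are more than $\delta$ apart. In particular the blocks are disjoint.

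Distribute the indices $i$ into $\tau^2$ \emph{groups} of $\tau^2$ indices each. For a group $G$, let $h_G$ and $g_G=f\circ h_G$ be the maps obtained from $h_{\mathbf v}$ and $g_{\mathbf v}$ by replacing $v_p$ with $0$ for all $p\in\bigcup_{i\in G}\cP_i$. Then
\begin{equation}\label{eq.agree}
g_{\mathbf v}=g_G\quad\text{outside }\bigcup_{i\in G}Z_i.
\end{equation}
We say that $(x,G)$ \emph{succeeds} if there are $y\in W^u_{g_G}(x,\ell)$ and $j\in J$ with $g_{\mathbf v}^j(y)\in V_0$. The plaque in this definition is that of $g_G$, so it does not depend on the variables being tested.

\begin{lemma}\label{l.trials}
There is a constant $\kappa'>0$ such that each pair $(x,G)$ fails with probability at most $(1-\kappa')^{\tau^2}$.
\end{lemma}

\begin{proof}
Condition on all $v_p$ outside the blocks of $G$. This fixes $g_G$. For $i\in G$, the plaque $W^u_{g_G}(x,\ell)$ crosses $P_i$ at a point $y_i$, and contains the disks
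$$\Delta_i=W^u_{g_G}(y_i,\delta)\quad\text{and}\quad\Delta_i'=W^u_{g_G}(y_i,\delta/3).$$
Every ball $B(p,C_0\delta)$ that meets the $2\delta$-neighborhood of $P_i$ has $p\in\cP_i$. So $h_G$ is the identity on that neighborhood, and $h_{\mathbf v}|_{\Delta_i}$ depends only on the variables of the block $\cP_i$. For $y\in\Delta_i$, write $y^*=h_{\mathbf v}(y)$. Then $g_{\mathbf v}(y)=g_G(y^*)$.

Let $\mathcal E_i$ be the event that some $y\in\Delta_i'$ satisfies both
\begin{itemize}
\item[(a)] $g_G^j(y^*)\in V_0$ for some $j\in J$;
\item[(b)] $g_G^j(y^*)\notin B_x$ for $1\le j\le n$.
\end{itemize}
The events $\mathcal E_i$, $i\in G$, are conditionally independent. Each implies success, because (b) and \eqref{eq.agree} give $g^j_{\mathbf v}(y)=g^j_G(y^*)$ for $1\le j\le n$. It remains to bound the probability of $\mathcal E_i$ from below.

For (a), fix $y\in\Delta_i'$ and choose $p\in\cP$ with $d(p,y)\le\delta$. Then $p\in\cP_i$. Freeze all variables except $v_p$, and write $h_{\mathbf v}=H_2\circ h_{p,v_p}\circ H_1$. The point $H_1(y)$ lies in $B(p,3\delta)$, where $h_{p,v_p}$ is a translation. So $v_p\mapsto y^*$ is a uniformly bi-Lipschitz embedding of the $\eta$-ball. For suitable constants $C_1$ and $c_1>0$, the law of $y^*$ therefore dominates $c_1$ times the normalized volume on some ball of radius $\rho=\eta/C_1$. Definition~\ref{d.spread}, applied to $g_G$, shows that (a) holds with probability at least $c_1\kappa$.

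For (b), fix $\mathbf v$. As $h_{\mathbf v}$ is $C^2$ close to the identity, $h_{\mathbf v}(\Delta_i)$ is a $u$-disk of bounded curvature inside $B_x$. It contains the intrinsic ball of radius $0.8\delta$ around $y_i^*$, and $h_{\mathbf v}(\Delta'_i)$ lies in the ball of half that radius. By \eqref{eq.disjoint}, no point returns to $B_x$ at a time $j\le j_0$. By (U2), $B_x$ occupies a proportion at most $C\ell/\sigma$ of any intrinsic ball of radius $\sigma\le t_0$ in a $u$-disk. So Lemma~\ref{l.cover}(a) and \eqref{eq.j0} show that the proportion of points of $\Delta_i'$ violating (b) is at most
$$C\sum_{j_0<j\le n}\Big(\frac{\ell}{\lambda^j\delta}+\frac{\ell}{t_0}\Big)\le C\Big(\frac1\tau+n\ell\Big),$$
which tends to $0$ with $\delta$.

Now pick $y$ uniformly in $\Delta_i'$, independently of $\mathbf v$. By Fubini's theorem, (a) and (b) both hold with probability at least $\kappa'=c_1\kappa/2$. Hence $\mathcal E_i$ has probability at least $\kappa'$.
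\end{proof}

\subsection{Proof of Theorem~\ref{t.perturb}}
There are at most $\tau^2e^{C\tau}$ pairs $(x,G)$, and $\tau^2e^{C\tau}(1-\kappa')^{\tau^2}\to0$. So for small $\delta$ there is $\mathbf v$ for which all pairs succeed. Put $g=g_{\mathbf v}$.

Let $\cL$ be a leaf of $\cF^u_g$. Take $x'\in\cL$ as in Lemma~\ref{l.noreturn}, and $x\in\cN$ with $d(x,x')\le L^{-3N}$. The plaque $D=W^u_g(x',3\ell)$ lies in $B_x$. For $1\le j\le j_0$, the set $g^{-j}(D)$ misses $B_x$ by \eqref{eq.disjoint}. For $j>j_0$, its diameter is at most $6\ell\lambda^{-j}<\delta$ by \eqref{eq.j0}, so it meets at most one of the zones attached to $x$.

Thus $g^{-1}(D),\dots,g^{-N}(D)$ meet at most $N<\tau^2$ zones altogether. There is therefore a group $G$ none of whose zones is met. By \eqref{eq.agree}, $g_G=g$ on $g^{-j}(D)$ for $1\le j\le N$.

Since $(x,G)$ succeeds, there are $y\in W^u_{g_G}(x,\ell)$ and $j\in J$ with $g^j(y)\in V_0$. Lemma~\ref{l.past}, with $g'=g_G$ and $t=\ell$, gives $y'\in D$ with $d(y,y')\le C(e^{-\gamma N}+L^{-N})$. By \eqref{eq.N}, $d(g^jy,g^jy')\le C\delta^2$. For small $\delta$ this implies $g^j(y')\in V$. As $y'\in\cL$, the theorem is proved. \qed

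\section{Volume preserving diffeomorphisms}\label{s.conservative}

Fix a countable family of balls $B_i$, with dense centers and all rational radii. Let $2B_i$ be the concentric ball of twice the radius.

\subsection{Proof of Theorem~\ref{main.A}}
We work in $\PH^r_m(M)$ or in $\PH^r_\omega(M)$. Let $\cO_i$ be the set of maps all of whose non-empty compact bi-saturated sets meet $B_i$. Let $\cM_{i,q}$ be the set of maps $g$ all of whose $g^q$-invariant $u$-laminations meet $2B_i$. Both sets are open. Indeed the strong foliations vary continuously, so saturation, invariance and avoidance of an open set pass to Hausdorff limits.

\begin{lemma}\label{l.dense}
The closure of $\cM_{i,q}$ contains $\cO_i$.
\end{lemma}

\begin{proof}
Let $f\in\cO_i$. Apply Theorem~\ref{t.escape} to $f^q$, which has the same strong foliations as $f$. For every volume preserving $g$ near $f$, the points whose iterates $g^q(x),\dots,g^{kq}(x)$ all avoid $B_i$ have volume at most $Ce^{-ck}$. If $A$ is large and $k=\lfloor A\log\frac1\rho\rfloor$, this is less than half the volume of any ball of small radius $\rho$. So $f$ spreads small balls to $B_i$ at times $\{q,2q,\dots,kq\}$.

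By Theorem~\ref{t.perturb}, there is $g$ arbitrarily close to $f$ such that each leaf of $\cF^u_g$ has an iterate under $g^q$ that meets $2B_i$. Thus $g\in\cM_{i,q}$.
\end{proof}

By the lemma, the union of $\cM_{i,q}$ with the complement of $\overline{\cO_i}$ is open and dense. Let $\cR^u$ be the intersection of these sets over all $i$ and $q$, and put $\cR=\{f: f,f^{-1}\in\cR^u\}$. An accessible $f\in\cR$ lies in every $\cO_i$, hence in every $\cM_{i,q}$, and the same holds for $f^{-1}$. So both foliations are $f^q$-minimal for every $q$.

Suppose also that $p$ has period $q$ and that $E^c$ is contracted along its orbit. Then every unstable leaf through some neighborhood $U$ of $p$ meets the local stable manifold $W^s_{\rm loc}(p)$. Each leaf $\cL$ has an iterate $f^{qk}(\cL)$, $k\ge0$, that meets $U$. Otherwise, the accumulation set of these iterates would be a proper $f^q$-invariant $u$-lamination. By compactness we can take $k\le k_0$, with $k_0$ independent of $\cL$.

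Applying this to $f^{-qn}(\cL)$, we see that $\cL$ meets $f^{q(n-k)}(W^s_{\rm loc}(p))$ for some $k\le k_0$. Letting $n\to\infty$ gives $p\in\overline\cL$. So $\overline\cL$ contains the closure of the leaf $\cF^u(p)$. That closure is $f^q$-invariant, hence equal to $M$. The statement for $\cF^s$ follows by taking inverses. \qed

\subsection{Proof of Theorem~\ref{main.B}}
In this subsection the center is one-dimensional. We use two known facts. Accessibility holds on a $C^1$ open and $C^r$ dense set of these volume preserving maps \cite{RRU08}. Accessible ones are ergodic \cite{BW,RRU08}, and so transitive.

The first lemma adapts an argument from \cite[Section 6.4]{Y}.

\begin{lemma}\label{l.positive}
Let $g\in\PH^2_m(M)$ be accessible, and let $\Lambda\ne M$ be an invariant $u$-lamination. Then every Gibbs $u$-state supported in $\Lambda$ satisfies $\int\varphi^c\,d\mu>0$.
\end{lemma}

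\begin{proof}
We may assume that $\mu$ is ergodic. Let $\chi^s,\chi^c,\chi^u$ be the sums of its exponents in the three bundles. They add up to zero, since $g$ preserves volume.

If $\chi^c<0$, then the basin of $\mu$ has positive volume. Since $m$ is ergodic, $\mu=m$, which is impossible as $\Lambda\neq M$.

If $\chi^c=0$, apply Proposition~\ref{p.gibbs}(3) to $g$ and to $g^{-1}$. The entropy of $\mu$ along $\cF^s$, for $g^{-1}$, equals
$$h_\mu(g)=h^u_\mu=\chi^u=-\chi^s.$$
By Proposition~\ref{p.gibbs}(2), $\mu\in\Gibbs^u(g^{-1})$. Its support is then bi-saturated, so it equals $M$. This is again impossible.
\end{proof}

\begin{lemma}\label{l.SH}
Let $g$ be $C^2$ and partially hyperbolic, and let $\Lambda$ be an invariant $u$-lamination. If $\int\varphi^c\,d\mu>0$ for every Gibbs $u$-state supported in $\Lambda$, then $\Lambda$ has property SH.
\end{lemma}

\begin{proof}
By compactness these integrals exceed some $2b>0$. Choose $\vep$ such that $\varphi^c$ varies by less than $b$ over distances at most $\vep'=\vep\lambda/(\lambda-1)$. By Proposition~\ref{p.gibbs}(5), each $W^u_g(x,\vep)$, $x\in\Lambda$, contains a point $y$ with $S_N\varphi^c(y)>2bN$ for some $N\ge1$. This condition is open in $x$, so $N$ can be taken bounded.

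Starting from $x_0=x$, choose $y_k\in W^u_g(x_k,\vep)$ and $N_k$ in this way, and put $x_{k+1}=g^{N_k}(y_k)$. Let $T_k=N_0+\dots+N_{k-1}$. The points $g^{-T_k}(y_k)$ converge to a point $y\in W^u_g(x,2\vep')$. For $T_k\le j<T_{k+1}$, the point $g^j(y)$ is within $\vep'$ of $g^{j-T_k}(y_k)$. So the sum of $\varphi^c$ over this block of the orbit of $y$ is at least $bN_k$. The blocks have bounded length, and property SH follows.
\end{proof}

Let $\cO$ be the $C^1$ interior, in the space of Theorem~\ref{main.B}, of the set of accessible maps $g$ such that all invariant $u$-laminations of $g$ and of $g^{-1}$ are $s$-transverse.

We first check that $\cO$ is $C^r$ dense. By \cite{RRU08} and Theorem~\ref{main.A}, any map is $C^r$ approximated by a stably accessible $f$ whose strong foliations are $f$-minimal. Accessibility prevents $E^s\oplus E^u$ from being integrable. Proposition~\ref{p.ACW} (1) and (2), applied to $f$ and to $f^{-1}$, give $f\in\cO$.

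Now let $g\in\cO$, and suppose that $\Lambda\ne M$ is an invariant $u$-lamination. It is $s$-transverse, and it has property SH by Lemmas~\ref{l.positive} and \ref{l.SH}. Since $g$ is transitive, this contradicts Proposition~\ref{p.ACW}(4). So $\cF^u$ is $g$-minimal, and it is minimal by Proposition~\ref{p.ACW}(3). The same applies to $g^{-1}$, which proves the first assertion.

Finally, suppose that $f\in\cO$ has non-zero center exponent. Passing to the inverse, assume that it is positive. Then every Gibbs $u$-state of $f$ has positive center exponent \cite[Section 6.4]{Y}. By Lemma~\ref{l.SH}, $M$ has property SH, and Proposition~\ref{p.ACW}(5) gives the second assertion. \qed

\section{Anosov diffeomorphisms}\label{s.anosov}

By structural stability, $\mathcal A^r(M)$ is open in $\cD=\Diff^r(M)$. Here the hypothesis of Theorem~\ref{t.perturb} holds at a single time. This is what gives minimality and not only dynamical minimality.

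\begin{lemma}\label{l.anosov}
Let $f\in\mathcal A^r(M)$ and let $V_0$ be non-empty and open. Then $f$ spreads small balls to $V_0$ at times $J(\rho)$, where each $J(\rho)$ has one element.
\end{lemma}

\begin{proof}
We use (U1)--(U3) and Lemma~\ref{l.cover} for the full unstable bundle $E^c\oplus E^u$. This is legitimate, because $f$ is also partially hyperbolic with this unstable bundle and trivial center.

As $M$ is connected, $f$ is topologically mixing and its full unstable foliation is minimal. So there is $n_0$ such that $f^{n_0}(D)$ meets $V_0$ for every full unstable plaque $D$ of radius $t_0/5$. By compactness there are $\kappa_0>0$, a $C^1$ neighborhood of $f$, and a thin cone field around $E^c\oplus E^u$ preserved by its elements, with the following property. For every $g$ in the neighborhood, $g^{-n_0}(V_0)$ occupies a proportion at least $\kappa_0$ of each intrinsic ball of radius $t_0/4$ tangent to the cone field.

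A ball $B$ of small radius $\rho$ contains a box of volume comparable to $m(B)$ that is foliated by parallel flat disks of radius $\rho/C$ tangent to the cone field. Let $j$ be the least integer with $\lambda^j\rho/C\ge t_0$. Lemma~\ref{l.cover}(b) and Fubini's theorem give
$$m(B\cap g^{-j-n_0}V_0)\ge C^{-1}\kappa_0\,m(B)$$
for all $g$ that are $C^2$ close to $f$. Take $J(\rho)=\{j+n_0\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{main.C}}
Let $\cM_i\subset\mathcal A^r(M)$ be the set of maps all of whose strong unstable leaves meet $2B_i$. It is open, since by compactness the intersection occurs within a bounded leafwise distance of each point.

By Lemma~\ref{l.anosov} and Theorem~\ref{t.perturb}, any $f\in\mathcal A^r(M)$ is approximated by maps $g$ such that, for a single $n$, every leaf of $\cF^u_g$ meets $g^{-n}(2B_i)$. Since $g^n$ permutes the leaves, $g\in\cM_i$. So $\bigcap_i\cM_i$ is residual, and $\cF^u$ is minimal for its elements. \qed

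\subsection{Proof of Corollary~\ref{main.D}}
Stable accessibility is $C^r$ dense when the center is one-dimensional \cite{BHHTU}. So, by Theorem~\ref{main.C}, there is a $C^r$ dense set of $f\in\mathcal A^r(M)$ for which $\cF^u$ is minimal and $E^s\oplus E^u$ is not integrable. For such $f$, the foliation $\cF^s$ is the full stable foliation, so it is minimal. Property SH holds because $E^c$ is uniformly expanded. Proposition~\ref{p.ACW}(5) completes the proof. \qed

\appendix
\section{Proof of Lemma~\ref{l.past}}\label{s.appendix}

Put $x_j=(g')^{j-N}(x)$ for $0\le j\le N$. The hypothesis gives $g^{-N}(x')=(g')^{-N}(x')$, so this point is within $L^Nd(x,x')$ of $x_0$. Translate $g^{-N}(D)$, in a chart, so that $g^{-N}(x')$ is sent to $x_0$. Call the result $\Delta_0$, and put $\Delta_j=(g')^j(\Delta_0)$. Then $\Delta_j$ is pointwise within $CL^{2N}d(x,x')$ of $g^{j-N}(D)$. In particular, $\Delta_j$ stays in a small ball around $x_j$.

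Use exponential charts at the points $x_j$, with coordinates $(z,w)\in E^u\oplus E^{cs}$. In these charts the derivative of $g'$ is $\vep$-close to a block diagonal matrix $(A_j,B_j)$. Here $\vep$ is as small as we like once $\cU_0$ and $t_0$ are small. If $a_j=\|A_j^{-1}\|^{-1}$, then $a_j>1$ and $\|B_j\|\le\theta a_j$, for a constant $\theta<1$.

The maps preserve the cone of secants of slope at most $1$. So each $\Delta_j$ is the graph of a $1$-Lipschitz function $\phi_j$ with $\phi_j(0)=0$. The local unstable leaf of $g'$ at $x_j$ is the graph of another such function $\phi'_j$, defined on a larger domain. Put
$$e_j=\sup_{z\ne0}\frac{|\phi_j(z)-\phi_j'(z)|}{|z|}\le2.$$
Let $(z_1,w_1)$ and $(z_2,w_2)$ be the images of $(z,\phi_j(z))$ and $(z,\phi'_j(z))$. Then
$$|w_1-w_2|\le(\|B_j\|+\vep)e_j|z|,\qquad|z_1-z_2|\le\vep e_j|z|,\qquad|z_1|\ge(a_j-2\vep)|z|.$$
Since $w_1=\phi_{j+1}(z_1)$, $w_2=\phi'_{j+1}(z_2)$ and $\phi'_{j+1}$ is $1$-Lipschitz,
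$$e_{j+1}\le\frac{\|B_j\|+2\vep}{a_j-2\vep}\,e_j\le e^{-\gamma}e_j$$
for a constant $\gamma>0$. Hence $e_N\le2e^{-\gamma N}$.

If the constant in the lemma is large, $\Delta_N$ is obtained from $D=W^u_g(x',3t)$ by moving each point less than $t/10$. By a degree argument, the domain of $\phi_N$ contains the ball of radius $2t$, and therefore the projection of $W^u_{g'}(x,t)$. So every point of $W^u_{g'}(x,t)$ is within $Ce^{-\gamma N}$ of $\Delta_N$, which is within $CL^{2N}d(x,x')$ of $D$. \qed

\end{document}
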